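\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathbb D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\tO}{\widetilde O}

\title{Spatial diffusion in the two-dimensional\\ stochastic acceleration problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a particle moving in the plane in a stationary mixing potential of amplitude $\sqrt\delta$ converges to a spatial Brownian motion on all time scales $\delta^{-1}\ll t\le\delta^{-5/3+\eta}$, for any $\eta>0$. We also obtain the rate $\delta^{1/2-\eta}$ for the momentum diffusion limit, and prove both limits in a typical fixed medium. This extends, under weaker hypotheses, the theorem of Komorowski and Ryzhik \cite{KR2} for times of order $\delta^{-1}$.
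\end{abstract}

\section{Introduction}

A particle that crosses a weak random potential is deflected many times by small angles. Its direction should therefore diffuse, and after many mean free times its position should resemble a Brownian motion. For the Hamiltonian $|v|^2/2+\sqrt\delta H(x)$, with $H$ a stationary mixing field, the mean free time is of order $1/\delta$. Taking it as the unit of time and length, one arrives at the equations
\begin{equation}\label{ode}
\frac{dX^\delta}{dt}=V^\delta,\qquad
\frac{dV^\delta}{dt}=-\frac1{\sqrt\delta}\nabla H\Big(\frac{X^\delta}{\delta}\Big),\qquad
X^\delta(0)=0,\quad V^\delta(0)=v_0 .
\end{equation}

Kesten and Papanicolaou \cite{KP} proved in dimension three and higher that, on bounded time intervals, $V^\delta$ converges in law to a diffusion on a sphere. The plane is harder because the path crosses itself. D\"urr, Goldstein and Lebowitz \cite{DGL} treated planar potentials built from Poisson scatterers, and Komorowski and Ryzhik \cite{KR2} treated bounded, uniformly mixing ones. The theorem of \cite{KR2} concerns bounded time intervals, gives no rate, and averages over the medium.

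In dimension three and higher, Komorowski and Ryzhik \cite{KR3} also obtained a rate $\delta^{\alpha}$ and spatial diffusion up to times $\delta^{-\alpha}$, for some unspecified $\alpha>0$. Their proof stops the path at its first near self-intersection, so it does not apply in the plane. Spatial diffusion has been derived for Poisson scatterers in other regimes as well: in the plane for sparser circular barriers \cite{BNP} and for hard disks at low density \cite{BNPP}, and in space for hard spheres at low density, by Lutsko and T\'oth \cite{LT}. T\'oth \cite{T1} proved a version of the last result in a typical fixed medium. The Poisson model at weak coupling beyond the kinetic scale is among the topics of his lectures \cite{T2}, with which we have not been able to make a detailed comparison. We know of no earlier result for mixing potentials in the plane that goes past bounded times in \eqref{ode}.

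In this paper we follow the planar dynamics \eqref{ode} up to time $\delta^{-2/3+\eta}$ and prove an invariance principle for the position throughout this range. We also bound the error of the momentum diffusion approximation by $C\delta^{1/2-\eta}(1+t)$. If the initial direction is random, both limits hold without averaging over the medium. Our hypotheses follow from those of \cite{KR2}, and they admit unbounded potentials such as Poisson and Gaussian fields.

We take from \cite{KR2} the idea that only nearly tangential self-intersections have to be excluded. In that paper they are shown to be rare by comparison with the limit diffusion, which resolves angles only down to a very small power of $\delta$. We estimate occupation times of the true trajectory directly, with Lyapunov functions modelled on the Green function of Kolmogorov's operator. These estimates hold down to the angle $\delta^{1/3}$. They bound the number of self-intersections, and that number in turn bounds the error in the martingale property from which the estimates were derived. The argument closes because a single crossing turns the particle very little, whatever its past. This last fact follows from cancellation along all straight segments at once.

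Section~\ref{s:main} states the hypotheses and Theorem~\ref{main}. Section~\ref{s:stop} introduces the stopped dynamics and its approximate martingale property, Proposition~\ref{ito}, which is proved in Section~\ref{s:ito}. In Section~\ref{s:proof} we estimate the stopping time and prove the theorem. Two geometric lemmas and the construction of the Lyapunov function are left to the appendices.

\section{Preliminaries and the main result}\label{s:main}

\subsection{The notation}

Let $\T=\R/2\pi\mathbb Z$, $e(\theta)=(\cos\theta,\sin\theta)$ and $n(\theta)=e'(\theta)$. We write $\D(x,\rho)$ for an open disk and put $\langle x\rangle=(1+|x|^2)^{1/2}$. A \emph{phase point} is a pair $z=(x,\theta)\in\R^2\times\T$. Its coordinates relative to $z_0=(x_0,\vartheta)$ are
\[
q_1=(x-x_0)\cdot e(\vartheta),\qquad q_2=(x-x_0)\cdot n(\vartheta),\qquad q_3=\theta-\vartheta\in(-\pi,\pi],
\]
and we set
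\[
N_{z_0}(z)=N(q)=(q_1^6+q_2^4+q_3^{12})^{1/12}.
\]
For $\alpha\le1$ the set $\{N_{z_0}\le\alpha\}$ has dimensions $\alpha^2\times\alpha^3\times\alpha$. In particular $|x-x_0|\le2\alpha^2$ on it.

\subsection{The random medium}

Let $H$ be a strictly stationary random field on $\R^2$, with mean zero and covariance $R(y)=\E[H(y)H(0)]$. We make three assumptions.
\begin{enumerate}
\item[(H1)] The realizations are of class $C^3$, and $\|H\|_{C^3(\D(0,1))}$ has moments of all orders.
\item[(H2)] Let $\alpha_H(\rho)$ be the supremum of $|\PP(A\cap B)-\PP(A)\PP(B)|$ over events $A$ determined by $H$ in $\D(0,\rho)$ and $B$ determined by $H$ outside $\D(0,2\rho)$. Then $\alpha_H(\rho)=O(\rho^{-m})$ as $\rho\to\infty$, for every $m$.
\item[(H3)] $R$ is smooth, and $\hat R$ does not vanish identically on any line through the origin.
\end{enumerate}
We use (H2) only through Davydov's inequality \cite{Da}. If $U_1$ is determined by the field in $\D(y,\rho)$ and $U_2$ by the field outside $\D(y,2\rho)$, it gives
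\begin{equation}\label{dav}
|\mathrm{Cov}(U_1,U_2)|\le C\alpha_H(\rho)^{1/2}\|U_1\|_{L^4}\|U_2\|_{L^4}.
\end{equation}
Thus $R$ decays faster than any power. The derivatives of a smooth covariance are bounded, so by interpolation $R$ is a Schwartz function.

The fields of \cite{KR2} satisfy (H1)--(H3). Indeed, (H3) is assumed there, and the uniform mixing coefficient used there dominates $\alpha_H$. As for (H1), smoothness of $R$ and the Sobolev embedding give $\E\|H\|^2_{C^k(\D(0,1))}<\infty$ for all $k$. Since $H$ is bounded in \cite{KR2}, the inequality $\|H\|_{C^3}\le C\|H\|_{C^0}^{1-3/k}\|H\|_{C^k}^{3/k}$ yields moments of order $2k/3$.

Unbounded examples include centered Poisson sums of a nonzero radial profile in $C_c^\infty$, and Gaussian fields with $R\in C_c^\infty$ and $\hat R(0)>0$.

\subsection{The main result}

By (H1), almost surely $H$ grows at most linearly, so conservation of energy gives a global solution of \eqref{ode}. Stationarity makes the starting point irrelevant. Rescaling time and multiplying $H$ by a constant reduces any $v_0\ne0$ to $v_0=e(\theta_0)$. We write $V^\delta=|V^\delta|e(\theta^\delta)$ and $Z^\delta=(X^\delta,\theta^\delta)$, with $\theta^\delta=0$ if $V^\delta=0$.

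Let $Z^0=(X^0,\theta^0)$ be the diffusion that starts at $(0,\theta_0)$ and has the generator
\[
\cL=e(\theta)\cdot\nabla_x+\partial_\theta\, a(\theta)\,\partial_\theta,
\]
where
\[
a(\theta)=-\int_0^\infty n(\theta)\cdot\nabla^2R(se(\theta))\,n(\theta)\,ds
=\frac1{4\pi}\int_\R k^2\hat R(kn(\theta))\,dk .
\]
By (H3), $a$ is smooth and positive. Let $\chi:\T\to\R^2$ solve $(a\chi')'=-e$, and put
\[
\Sigma=\frac1\pi\int_\T a\,\chi'\otimes\chi'\,d\theta=\frac1\pi\int_\T e\otimes\chi\,d\theta .
\]
This matrix is positive definite, because $k\cdot\chi'\equiv0$ forces $k\cdot e\equiv0$. For an isotropic field it equals $a^{-1}I$.

\begin{theorem}\label{main}
Assume {\rm(H1)--(H3)} and let $\eta>0$.
\begin{enumerate}
\item[(i)] Suppose that $T_\delta\to\infty$ as $\delta\to0$ and that $T_\delta\le\delta^{-2/3+\eta}$. For every $\theta_0$, the processes $T_\delta^{-1/2}X^\delta(T_\delta\,\cdot)$ converge in law in $C([0,1];\R^2)$ to the Brownian motion with covariance matrix $\Sigma$.
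\item[(ii)] For every $\theta_0$ and $t_*<\infty$, the processes $(X^\delta,V^\delta)$ converge in law in $C([0,t_*];\R^4)$ to $(X^0,e(\theta^0))$. Moreover, for all $\delta\in(0,1]$, $t\ge0$ and $F\in C_b^\infty(\R^2\times\T)$,
\begin{equation}\label{rate}
|\E F(Z^\delta(t))-\E F(Z^0(t))|\le C\delta^{-\eta}(1+t)\big(\delta^{1/2}[F]+\delta^{2/3}\|F\|_\infty\big).
\end{equation}
Here $[F]=\sum_{1\le|\beta|\le3}\|\partial^\beta F\|_\infty$, and $C$ depends only on $\eta$ and the law of $H$.
\item[(iii)] Let $\theta_0$ be uniform on $\T$ and independent of $H$. Let $\Xi^\delta$ be the process in {\rm(i)} or in {\rm(ii)}, and let $\Xi$ be its limit. Then $\E[\Psi(\Xi^\delta)\,|\,H]\to\E\Psi(\Xi)$ in $L^2(\PP)$ for every bounded continuous functional $\Psi$.
\end{enumerate}
\end{theorem}

The first sentence of (ii) contains Theorem 2.1 of \cite{KR2}. In the original time variable, the range in (i) is $\delta^{-1}\ll t\le\delta^{-5/3+\eta}$.

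Here is a heuristic explanation of the exponent $2/3$. In time $s$ the particle deviates from a straight line by $s^{3/2}$. This equals the correlation length $\delta$ when $s=\delta^{2/3}$, and by then the direction has changed by $\delta^{1/3}$. A particle that meets its past at a larger angle crosses it, while at a smaller angle it may follow it. Up to time $T$ one expects about $T\alpha^2$ crossings at angles below $\alpha$, so the first dangerous one comes at $T\approx\delta^{-2/3}$. We expect diffusion to persist beyond that time, but we do not prove it.

The passage from $\cL$ to $\Sigma$ uses the usual correctors. Let the matrix function $\chi_2$ solve $(a\chi_2')'=\frac12\Sigma-e\otimes\chi$ on $\T$. For $\psi=\psi(x)$ put $\psi^\sharp=\psi+\chi\cdot\nabla\psi+\chi_2:\nabla^2\psi$. Direct computation gives
\begin{equation}\label{corr}
|\cL\psi^\sharp-\tfrac12\Sigma:\nabla^2\psi|\le C|\nabla^3\psi| .
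\end{equation}

\section{The stopped dynamics}\label{s:stop}

We drop the superscript $\delta$, and we may assume $\eta\le1/10$. For a small $\kappa\in(0,1)$ set
\begin{equation}\label{par}
\begin{gathered}
r=\delta^{-\kappa},\qquad K=\lceil\delta^{-\eta/10}\rceil,\qquad \lambda=\delta^{1/3},\qquad \gamma=K^4\lambda,\\
p=\lceil r^7\rceil,\qquad \ell=2r\delta,\qquad w=5r\delta .
\end{gathered}
\end{equation}
The time horizon $T$ is an integer with $1\le T\le\lambda^{-2}$. Constants $C,c>0$ may depend on $\eta$, $\kappa$ and the law of $H$, but not on $\delta$ or $T$. Throughout, $\delta$ is small.

We write $A\lesssim B$ if $A\le Cr^kB$ with a numerical exponent $k$, independent of $\eta$ and $\kappa$. We write $A=\tO(B)$ if $|A|\lesssim B$. Only finitely many exponents $k$ occur, and we fix $\kappa$ so small that $r^{k+10}\le K$ for all of them. A quantity is \emph{negligible} if it is $O(\delta^m)$ for every $m$.

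\subsection{An estimate for short times}

Let $\Omega_\delta$ be the event that $|\nabla^jH(y)|\le r$ for $j\le3$ and $|y|\le2\delta^{-2}$, and that
\begin{equation}\label{line}
\Big|\int_0^s\nabla^jH(y+ue(\theta))\,du\Big|\le r\sqrt s
\quad\text{for } j=1,2,\ \ |y|\le\delta^{-2},\ \ \theta\in\T,\ \ 0\le s\le\delta^{-1}.
\end{equation}

\begin{lemma}
The probability of the complement of $\Omega_\delta$ is negligible.
\end{lemma}

\begin{proof}
The pointwise bounds follow from (H1) and a union bound. They imply \eqref{line} for $s\le1$.

Fix $y$, $\theta$ and $s\in[1,\delta^{-1}]$. Let $F$ be a partial derivative of $H$ of order one or two, so that $\E F=0$. By \eqref{dav}, $\E\prod_{i=1}^{2m}F(y+u_ie(\theta))$ is negligible if some $u_i$ is at distance at least $r$ from all the others. The remaining configurations consist of at most $m$ clusters, and have volume at most $C_m(rs)^m$ in $[0,s]^{2m}$. Hence $|\int_0^sF(y+ue(\theta))du|$ exceeds $r\sqrt s/10$ with probability at most $C_mr^{-m}$, for every $m$.

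Now take a union bound over a $\delta^3$-net of triples $(y,\theta,s)$. By the pointwise bounds, passing to the nearest point of the net changes the integral by $O(r\delta)$.
\end{proof}

From now on we work under $\PP_\delta=\PP(\,\cdot\,|\Omega_\delta)$, with expectation $\E_\delta$. This changes probabilities negligibly. On $[0,T+1]$ conservation of energy gives $|V|=1+O(r\sqrt\delta)$ and $|X|/\delta\le\delta^{-2}/2$. Also $|\dot\theta|\le2r\delta^{-1/2}$. Differences of angles along a path always refer to a continuous real lift.

The next lemma holds for every field in $\Omega_\delta$, so it remains available where the particle meets its past. Its proof is an elementary case of the averaging device of Catellier and Gubinelli \cite{CG}. Time averages of the force and of its gradient serve a similar purpose in the work of Bodineau and Le Bris \cite{BL} on a particle in a free gas.

\begin{lemma}\label{short}
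If $s,t\in[0,T+1]$ and $|t-s|\le\lambda^2/r$, then $|\theta(t)-\theta(s)|\le4r|t-s|^{1/2}$.
\end{lemma}

\begin{proof}
Let $s<t$. Put
\[
v=V(s),\qquad y(u)=\delta^{-1}X(s+\delta u)-uv,\qquad J(u,y)=\int_0^u\nabla H(y+u'v)\,du' .
\]
Then $y'(u)=V(s+\delta u)-v$, and \eqref{line} gives $|J|,|\nabla_yJ|\le2r\sqrt u$. Differentiating $J(u,y(u))$ and using \eqref{ode}, we find
\[
y'(u)=-\sqrt\delta\,J(u,y(u))+\sqrt\delta\int_0^u\nabla_yJ(u',y(u'))\,y'(u')\,du' .
\]
So $M=\max_{[0,u]}|y'|$ satisfies $M\le2r\sqrt{\delta u}+2r\sqrt\delta\,u^{3/2}M$. For $u=(t-s)/\delta$ the coefficient of $M$ on the right is at most $2r^{-1/2}$. Therefore $|V(t)-V(s)|\le3r\sqrt{t-s}$.
\end{proof}

\subsection{The stopping times}

We treat two settings together. In the \emph{one-particle setting}, $\theta_0$ is constant, or random and independent of $H$. The $\sigma$-algebra $\cF_t$ is generated by $(X,V)$ on $[0,t]$.

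The \emph{two-particle setting} is needed only for part (iii) of the theorem. There another solution $(\bar X,\bar V)$ of \eqref{ode}, the \emph{background}, moves in the same medium. The two initial angles are uniform, and independent of each other and of $H$. The whole background on $[0,T]$ is included in $\cF_0$. Let $\bar S$ be its stopping time \eqref{S}, constructed in the one-particle setting. If $\bar S<T$, all stopping times of $Z$ are set to zero. The pathwise statements below concern the event $\{\bar S=T\}\in\cF_0$.

Let $t_k=k/p$ and $I_k=[t_k,t_{k+1})$. An \emph{arc} is the restriction of $Z$ or $\bar Z$ to an interval $[t_j,t_{j+1}]\subset[0,T]$. During $I_k$, the \emph{old} arcs are those of $Z$ with $j\le k-2$ and all those of $\bar Z$.

A time $t\in[0,T]$ is an \emph{encounter} if $|X(t)-x|\le w$ for some point $(x,\vartheta)$ of an old arc. The \emph{angle} of the encounter is the minimum of $|\sin(\theta(t)-\vartheta)|$ over all such points. We denote the set of encounters by $\cE$.

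Let $S_1,\dots,S_4$ be the first times $t\le T$ at which, respectively,
\begin{enumerate}
\item $|\theta(t)-\theta(s)|\ge r^3\sqrt{t-s}$ for some $s\ge0$ with $\lambda^2/r\le t-s\le1$;
\item for some $x\in\mathbb Z^2$, the total time spent by $X$ in $\D(x,3)$ reaches $r^2$;
\item $t$ is an encounter of angle at most $\gamma$;
\item $t\in I_k$, and $[t_k,t]$ contains $K$ encounters at mutual distances at least $\lambda^2$.
\end{enumerate}
A time is infinite if its condition is never met. The finite infima are attained, so these are stopping times. Put $S'=\min(T,S_1,\dots,S_4)$.

By Lemma~\ref{short} and the definition of $S_1$, for $s,t\le S'$ with $|t-s|\le1$ we have
\begin{equation}\label{hold}
|\theta(t)-\theta(s)|\le r^3|t-s|^{1/2},\qquad N_{Z(t)}(Z(s))\le2r^3|t-s|^{1/2}.
\end{equation}
In particular the direction changes by at most $2r^{-1/2}$ in time $2/p$, and
\begin{equation}\label{chord}
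|X(t)-X(s)|\ge|t-s|/2\qquad\text{if } |t-s|\le2/p .
\end{equation}
The same bounds hold for the background. All arcs that meet a given unit disk lie in a single disk $\D(x,3)$ with $x\in\mathbb Z^2$. Hence, up to time $S'$,
\begin{equation}\label{few}
\text{at most $2pr^2$ old arcs meet any unit disk.}
\end{equation}

\subsection{The geometry of the encounters}

The two lemmas below are deterministic and are proved in Appendix~\ref{a:geom}. The first is a quantitative form of the transversality argument of \cite{KR2}.

\begin{lemma}\label{cover}
Let $\gamma\le\alpha\le1$. The encounters in $I_k\cap[0,S')$ of angle at least $\alpha$ can be covered by $\tO(K)$ intervals of length $5w/\alpha$.
\end{lemma}

Put $b=5w/\gamma=25r\lambda^2K^{-4}$ and $\cB=\cE+[0,b]$. The event $\{t\in\cB\}$ belongs to $\cF_t$. The components of $\cB$ have length at least $b$, and by Lemma~\ref{cover} the set $\cB\cap[0,S')$ has measure $\tO(Kb)$ in each unit interval. Therefore
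\begin{equation}\label{bad}
\begin{gathered}
\text{$\cB\cap[0,S')$ is a disjoint union of intervals of length at most $b$,}\\
\text{and $\tO(K)$ of them meet any unit interval.}
\end{gathered}
\end{equation}

The second lemma converts the number of encounters into an occupation time.

\begin{lemma}\label{cells}
On $\{t_k\le S'\}$ there is an $\cF_{t_k}$-measurable finite set $\cN_k$ of phase points, with positions in $\D(X(t_k),2)$, that has the following properties.
\begin{enumerate}
\item[(a)] For each encounter $t\in I_k\cap[\lambda^2,S']$ there is $z_0\in\cN_k$ with $N_{z_0}(Z(s))\le r^4\lambda$ for all $s\in[t-\lambda^2,t]$.
\item[(b)] For every phase point $z$,
\[
\sum_{z_0\in\cN_k}\frac{\lambda^4}{\min(1,\lambda+N_{z_0}(z))^4}\lesssim1 .
\]
\end{enumerate}
\end{lemma}

\subsection{The use of the mixing assumption}

Let $G_t=\{t<S',\ t\notin\cE\}\in\cF_t$, and let
\[
\hat Z(t)=(\hat X(t),\theta(t)),\qquad \hat X(t)=X(t)+\ell V(t),
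\]
be the linear prediction of $Z(t+\ell)$. On $G_t$ the point $\hat X(t)$ is at distance at least $r\delta$ from $X([0,t])$ and from the background. For the old arcs this follows from $w-\ell|V|\ge r\delta$. For the rest of the past, project on $e(\theta(t))$ and use that the direction is almost constant there.

The next two lemmas adapt the decorrelation argument and the expansion of \cite{KP,KR2}.

\begin{lemma}\label{mix}
Let $F_1,F_2$ be partial derivatives of $H$ of order one or two, and let $R_{12}(y)=\E[F_1(y)F_2(0)]$. Let $y=\hat X(t)/\delta$, and let $y'$ be $\cF_t$-measurable with $|y-y'|\le3r$. Then
\[
\one_{G_t}\E_\delta[F_1(y)|\cF_t]\qquad\text{and}\qquad
\one_{G_t}\big(\E_\delta[F_1(y)F_2(y')|\cF_t]-R_{12}(y-y')\big)
\]
are negligible in $L^1(\PP_\delta)$, uniformly in $t$ and $y'$.
\end{lemma}

\begin{proof}
We test against an $\cF_t$-measurable $U$ with $|U|\le\one_{G_t}$. Regard $U$ as a Borel function of the paths. We may take it to vanish unless $|y|\le\delta^{-2}$, $|y-y'|\le3r$, and the paths, divided by $\delta$, avoid $\D(y,r)$.

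Round $y$ and $y'$ to the lattice $\delta^m\mathbb Z^2$. Under $\PP_\delta$ this costs $O(r^2\delta^m)$. There are polynomially many possible pairs $(y_1,y_2)$ of rounded values, and $m$ is arbitrary. So it suffices to show that each pair contributes negligibly. For this we may replace $\PP_\delta$ by $\PP$ and fix the initial angles.

Let $U'$ be $U$ times the indicator that the rounded pair is $(y_1,y_2)$. Multiply $H$ by a smooth function equal to $0$ on $\D(y_1,r/2)$ and to $1$ outside $\D(y_1,2r/3)$. By uniqueness for \eqref{ode}, this does not change $U'$. Thus $U'$ is determined by the field outside $\D(y_1,r/2)$.

Now \eqref{dav} with $\rho=r/4$ proves the first claim, and also the second when $|y_1-y_2|<r/4$. If $|y_1-y_2|\ge r/4$, apply \eqref{dav} with $\rho=r/8$ to $F_1(y_1)$ and $U'F_2(y_2)$, and note that $R_{12}(y_1-y_2)$ is negligible.
\end{proof}

Define
\[
\zeta_1(t)=\dot\theta(t+\ell)-a'(\theta(t)),\qquad
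\zeta_2(t)=\dot\theta(t+\ell)\big(\theta(t+\ell)-\theta(t)\big)-a(\theta(t)).
\]
We use progressively measurable versions of their conditional expectations.

\begin{lemma}\label{local}
There is a progressively measurable $\nu\ge0$, with $\sup_{t\le T}\E_\delta\nu(t)$ negligible, such that
\[
\one_{G_t}\,\big|\E_\delta[\zeta_i(t)|\cF_t]\big|\le\tO(\sqrt\delta)+\nu(t),\qquad i=1,2 .
\]
\end{lemma}

\begin{proof}
Let $v=V(t)$, $y_u=X(t)/\delta+uv$ and $y=y_{2r}=\hat X(t)/\delta$. The pointwise bounds on $\Omega_\delta$ give
\begin{align*}
V(t+\ell)&=v-\sqrt\delta\int_0^{2r}\nabla H(y_u)\,du+\tO(\delta),\\
X(t+\ell)/\delta&=y-\sqrt\delta\int_0^{2r}(2r-u)\nabla H(y_u)\,du+\tO(\delta).
\end{align*}
Let $g$ be either $\theta-\theta(t)$ or $(\theta-\theta(t))^2/2$, viewed as a function of the velocity near $v$. With summation over repeated indices, the time derivative of $g(V)$ at time $t+\ell$ equals
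\begin{multline*}
-\frac{\partial_ig(v)\,\partial_iH(y)}{\sqrt\delta}
+\partial_{ij}g(v)\int_0^{2r}\partial_iH(y)\,\partial_jH(y_u)\,du\\
+\partial_ig(v)\int_0^{2r}(2r-u)\,\partial_{ij}H(y)\,\partial_jH(y_u)\,du+\tO(\sqrt\delta).
\end{multline*}
Apply Lemma~\ref{mix} and use the decay of $R$. On $G_t$, up to an error that is negligible in $L^1$, the conditional expectation of the first three terms is
\[
D_{ij}\,\partial_{ij}g+(\partial_jD_{ij})\,\partial_ig=\nabla\cdot(D\nabla g)(v),\qquad
D(v)=-\int_0^\infty\nabla^2R(sv)\,ds .
\]
Since $D(v)v=\nabla R(0)=0$, we have $D(v)=|v|^{-1}a(\theta)\,n(\theta)\otimes n(\theta)$. Hence $\nabla\cdot(D\nabla g)=|v|^{-3}\partial_\theta(a\partial_\theta g)$. For our two choices of $g$, this is $a'(\theta(t))+\tO(\sqrt\delta)$ and $a(\theta(t))+\tO(\sqrt\delta)$. Take for $\nu$ the sum of the moduli of the two negligible errors.
\end{proof}

Our final stopping time is
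\begin{equation}\label{S}
S=S'\wedge\inf\Big\{t:\int_0^t\nu(\tau)\,d\tau\ge\delta\Big\}.
\end{equation}

\subsection{The approximate martingale property}

We shall need test functions that vary on small scales. A smooth $f$ is \emph{admissible}, with weight $W(z)>0$ and scale $d(z)\in[\lambda,1]$, if two conditions hold. First,
\begin{equation}\label{adm}
|e(\theta)\cdot\nabla_xf|\le\frac W{d^2},\qquad
|\partial_\theta^{j+1}f|\le\frac W{d^{j+1}},\qquad
|\nabla_x\partial_\theta^jf|\le\frac W{d^{j+3}}\qquad(j=0,1,2).
\end{equation}
Second, the ratios $W(z')/W(z)$ and $d(z')/d(z)$ lie in $[c_*,1/c_*]$ whenever $N_z(z')\le c_*d(z)$. Here $c_*\in(0,1)$ does not depend on $\delta$. We also allow the real lift $f=\theta$, with $W=d=1$.

Write $W_t=W(Z(t))$ and $d_t=d(Z(t))$, and put
\[
\xi_f(t)=\one_{\{t<S,\ t\notin\cB\}}\sum_{i=1}^2\partial_\theta^if(\hat Z(t))\,\big(\zeta_i(t)-\E_\delta[\zeta_i(t)|\cF_t]\big).
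\]
This variable is $\cF_{t+\ell}$-measurable and has mean zero given $\cF_t$.

\begin{proposition}\label{ito}
For small $\delta$, all admissible $f$ and all $0\le s\le t\le S$,
\begin{equation}\label{path}
\Big|f(Z(t))-f(Z(s))-\int_s^t\big(\cL f(Z(\tau))+\xi_f(\tau)\big)\,d\tau\Big|
\le\frac\lambda r\Big(\frac{W_s}{d_s}+\int_s^t\frac{W_\tau}{d_\tau^3}\,d\tau\Big).
\end{equation}
Consequently, for stopping times $\sigma\le\sigma'\le S$,
\begin{equation}\label{dyn}
\Big|\E_\delta\Big[f(Z(\sigma'))-f(Z(\sigma))-\int_\sigma^{\sigma'}\cL f(Z)\,d\tau\,\Big|\,\cF_\sigma\Big]\Big|
\le\frac\lambda r\Big(\frac{W_\sigma}{d_\sigma}+\E_\delta\Big[\int_\sigma^{\sigma'}\frac{W_\tau}{d_\tau^3}\,d\tau\,\Big|\,\cF_\sigma\Big]\Big).
\end{equation}
In \eqref{dyn} the functions $f,W,d$ may depend on an $\cF_\sigma$-measurable parameter, provided $W$ is locally bounded uniformly in that parameter.
\end{proposition}

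The natural size of $\cL f$ is $Wd^{-2}$. The integrand on the right is smaller than this by a factor of at least $r$, at every scale $d\ge\lambda$.

\section{The proof of Proposition \ref{ito}}\label{s:ito}

We have to compare the integral of $\xi_f$ with that of
\begin{equation}\label{defect}
\cR_f(\tau)=\frac d{d\tau}f(Z(\tau))-\cL f(Z(\tau))
=(|V|-1)\,e\cdot\nabla_xf+(\dot\theta-a')\,\partial_\theta f-a\,\partial_\theta^2f .
\end{equation}

\subsection{The times away from encounters}

The points $\hat Z(\tau)$ and $Z(\tau+\ell)$ differ by $\tO(\delta^{1/2})$ in angle and by $\tO(\delta^{3/2})$ in position. On the segment between them $N_{Z(\tau)}\lesssim\delta^{1/2}$, so $W$ and $d$ are comparable there to $W_\tau$ and $d_\tau$. Since $\delta^{1/2}\le d_\tau$, Taylor's formula and \eqref{adm} give
\begin{align*}
\partial_\theta f(Z(\tau+\ell))&=\partial_\theta f(\hat Z(\tau))+\partial_\theta^2f(\hat Z(\tau))\big(\theta(\tau+\ell)-\theta(\tau)\big)+\tO(\delta W_\tau d_\tau^{-3}),\\
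\partial_\theta^2f(Z(\tau+\ell))&=\partial_\theta^2f(\hat Z(\tau))+\tO(\delta^{1/2}W_\tau d_\tau^{-3}).
\end{align*}
Substituting in \eqref{defect} and using $|\dot\theta|\lesssim\delta^{-1/2}$, we obtain
\begin{equation}\label{expand}
\cR_f(\tau+\ell)=\sum_{i=1}^2\partial_\theta^if(\hat Z(\tau))\,\zeta_i(\tau)+\tO(\delta^{1/2}W_\tau d_\tau^{-3}).
\end{equation}
By Lemma~\ref{local}, for $\tau<S$ with $\tau\notin\cB$,
\begin{equation}\label{fresh}
|\cR_f(\tau+\ell)-\xi_f(\tau)|\lesssim\delta^{1/2}\frac{W_\tau}{d_\tau^3}+\frac{\nu(\tau)}\lambda\,\frac{W_\tau}{d_\tau}.
\end{equation}

\subsection{The short intervals}

Let $\tau\le T$ and $\tau\le\tau'\le\tau+2b$. Since $2b\le\lambda^2/r$, Lemma~\ref{short} shows that the coordinates of $Z(\tau')$ relative to $Z(\tau)$ are $\tO(b)$, $\tO(b^{3/2})$ and $\tO(b^{1/2})$. Join the two points by changing these coordinates one at a time, in this order.

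Along this route $N_{Z(\tau)}\lesssim\sqrt b\lesssim\lambda K^{-2}$, so $W$ and $d$ stay comparable to $W_\tau$ and $d_\tau$. The derivative of $f$ along the first leg is $e(\theta)\cdot\nabla_xf$. Thus \eqref{adm} gives
\[
|f(Z(\tau'))-f(Z(\tau))|+\int_\tau^{\tau'}|\cL f(Z)|\,du
\lesssim W_\tau\Big(\frac b{d_\tau^2}+\frac{b^{3/2}}{d_\tau^3}+\frac{b^{1/2}}{d_\tau}\Big).
\]
The last term dominates. Hence
\begin{equation}\label{cross}
\Big|\int_J\cR_f(u)\,du\Big|\lesssim\frac\lambda{K^2}\,\frac{W_\tau}{d_\tau}
\qquad\text{for every interval }J\subset[\tau,\tau+2b].
\end{equation}

\subsection{The summation}

Write
\[
\int_s^t\cR_f(\tau)\,d\tau=\int_s^t\cR_f(\tau+\ell)\,d\tau+\int_s^{s+\ell}\cR_f(\tau)\,d\tau-\int_t^{t+\ell}\cR_f(\tau)\,d\tau .
\]
Since $\ell\le b$, estimate \eqref{cross} applies to the last two integrals. It also applies to the contribution of each interval from \eqref{bad}, intersected with $[s,t]$. For the other times we use \eqref{fresh}.

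Let $\mu$ be the measure on $[s,t]$ with density $\nu/\lambda$, plus atoms of mass $\lambda K^{-2}$ at $s$, at $t$ and at the left ends of those intervals. We have shown that
\begin{equation}\label{sum}
\Big|\int_s^t(\cR_f-\xi_f)\,d\tau\Big|\lesssim\delta^{1/2}\int_s^t\frac{W_\tau}{d_\tau^3}\,d\tau+\int\frac{W_\tau}{d_\tau}\,\mu(d\tau).
\end{equation}
By \eqref{bad} and \eqref{S}, the measure $\mu$ gives mass $\tO(\lambda/K)$ to each unit interval.

For $\tau\in[s,t]$ let $h=(c_*d_\tau)^2/(4r^6)$. By \eqref{hold}, the values of $W$ and $d$ along the path on $[\tau-h,\tau]\cap[s,t]$ are comparable to $W_\tau$ and $d_\tau$. Treating the cases $\tau-h\le s$ and $\tau-h>s$ separately, we get
\[
\frac{W_\tau}{d_\tau}\lesssim\frac{W_s}{d_s}\one_{\{\tau\le s+1\}}+\int_{s\vee(\tau-1)}^\tau\frac{W_u}{d_u^3}\,du .
\]
Integrate this against $\mu$, and note that $\delta^{1/2}\le\lambda/K$. The right side of \eqref{sum} is then at most $\tO(\lambda/K)$ times the parenthesis in \eqref{path}. By the choice of $\kappa$, this factor is at most $\lambda/r$, which proves \eqref{path}.

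Finally, if $A\in\cF_\sigma$, the event $A\cap\{\sigma\le\tau<\sigma'\}$ belongs to $\cF_\tau$, and on it the parameter of $f$ is $\cF_\tau$-measurable. Hence $\E_\delta[\int_\sigma^{\sigma'}\xi_f\,d\tau|\cF_\sigma]=0$, and \eqref{dyn} follows. \qed

\section{The proof of Theorem \ref{main}}\label{s:proof}

The main remaining step is to show that the particle is rarely stopped.

\begin{theorem}\label{stop}
In the one-particle setting $\PP_\delta(S<T)\lesssim\gamma^2T$. In the two-particle setting $\PP_\delta(S<T)\lesssim\gamma^2T+\gamma$.
\end{theorem}

\subsection{Two estimates of occupation times}

The following function is constructed in Appendix~\ref{a:kol}. Derivatives are taken in $q=(q_1,q_2,q_3)$.

\begin{lemma}\label{kol}
Let $L_0=\partial_1+q_3\partial_2+a_0\partial_3^2$, where $\min a\le a_0\le\max a$. There is a smooth $\Phi\ge0$ on $\R^3$ such that
\[
L_0\Phi\le-c(1+N)^{\kappa-6},\qquad
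|\partial_1^i\partial_2^j\partial_3^k\Phi|\le C_{ijk}(1+N)^{\kappa-4-2i-3j-k}.
\]
It depends continuously on $a_0$, and the constants do not depend on $a_0$.
\end{lemma}

\begin{lemma}\label{occ}
Let $\sigma\le S$ be a stopping time, and let $z_0=(x_0,\vartheta)$ be $\cF_\sigma$-measurable with $|x_0|\le10T$. Then
\begin{equation}\label{large}
\E_\delta\Big[\int_\sigma^S\langle X(t)-x_0\rangle^{-2}\,dt\,\Big|\,\cF_\sigma\Big]\le Cr^{2/3},
\end{equation}
and for $\lambda\le\alpha\le1$
\begin{equation}\label{small}
\E_\delta\Big[\int_\sigma^S\one_{\{N_{z_0}(Z(t))\le\alpha\}}\,dt\,\Big|\,\cF_\sigma\Big]
\lesssim\frac{\alpha^6}{\min\big(1,\alpha+N_{z_0}(Z(\sigma))\big)^4}.
\end{equation}
\end{lemma}

\begin{proof}
Abbreviate $\mathcal I(g)=\E_\delta[\int_\sigma^Sg(Z(t))\,dt|\cF_\sigma]$.

\emph{The proof of \eqref{large}.} Let $\varrho^2=B^2+(x-x_0)\cdot\Sigma^{-1}(x-x_0)$ and $\psi=\varrho^\kappa$. In two dimensions $\Sigma:\nabla^2\psi\ge\kappa^2\varrho^{\kappa-2}$. Also $|\nabla^j\psi|\le C_j\varrho^{\kappa-j}$, uniformly in $B\ge1$. By \eqref{corr} we can fix $B$ so large that $\cL\psi^\sharp\ge\frac14\kappa^2\varrho^{\kappa-2}$.

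The function $\psi^\sharp$ is admissible with $W=C\varrho^{\kappa-1}$ and $d=1$. Along the path $|\psi^\sharp|+\varrho^\kappa\le CT^\kappa\le Cr^{2/3}$. Hence \eqref{dyn} gives
\[
\tfrac14\kappa^2\,\mathcal I(\varrho^{\kappa-2})\le Cr^{2/3}+Cr^{-1}\mathcal I(\lambda\varrho^{\kappa-1}).
\]
Now $\lambda\varrho^{\kappa-1}\le\varrho^{\kappa-2}+\lambda^2\varrho^\kappa$ and $\lambda^2T\le1$. Absorbing $Cr^{-1}\mathcal I(\varrho^{\kappa-2})$ on the left, we get $\mathcal I(\varrho^{\kappa-2})\le Cr^{2/3}$. This implies \eqref{large}.

\emph{The proof of \eqref{small}.} Use the coordinates $q$ relative to $z_0$, and take $\Phi$ with $a_0=a(\vartheta)$. Let $\omega\ge0$ be smooth, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Put
\[
f=\omega(N)\,\alpha^{\kappa-4}\,\Phi\Big(\frac{q_1}{\alpha^2},\frac{q_2}{\alpha^3},\frac{q_3}\alpha\Big),\qquad
d=\min(1,\alpha+N),\qquad W=\frac{Cd^{\kappa-4}}{\langle x-x_0\rangle^2}.
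\]
The bounds \eqref{adm} follow from Lemma~\ref{kol}, because $e(\theta)\cdot\nabla_x=\cos q_3\,\partial_1+\sin q_3\,\partial_2$ and $|q_3|\le d$ on the support of $f$.

To check the second condition of admissibility, let $N_z(z')\le c_*d(z)$. If $N_{z_0}(z)\le2$, then $|q_3|\le2d$, so the coordinates of $z'$ and $z$ differ by $O(c_*d^2)$, $O(c_*d^3)$ and $O(c_*d)$. For small $c_*$, homogeneity and continuity of $N$ give $|N_{z_0}(z')-N_{z_0}(z)|\le d(z)/2$. If $N_{z_0}(z)>2$, then $d(z')=d(z)=1$. Thus $f$ is admissible.

We have
\[
\cL-L_0=(\cos q_3-1)\partial_1+(\sin q_3-q_3)\partial_2+(a(\vartheta+q_3)-a_0)\partial_3^2+a'\partial_3 .
\]
So $\cL f\le-cd^{\kappa-6}+Cd^{\kappa-5}$ where $N\le1/2$. Elsewhere $\cL f$ is bounded, and it vanishes where $N\ge1$. Therefore, everywhere,
\[
\cL f\le-cWd^{-2}+C\langle x-x_0\rangle^{-2}.
\]
Apply \eqref{dyn} and \eqref{large}, and use $0\le f\le CW$ and $\lambda\le d$. The result is
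\[
c\,\mathcal I(Wd^{-2})\le CW_\sigma+Cr^{2/3}+r^{-1}\mathcal I(Wd^{-2}).
\]
Hence $\mathcal I(Wd^{-2})\lesssim d_\sigma^{-4}$. On $\{N\le\alpha\}$ we have $Wd^{-2}\ge c\alpha^{\kappa-6}\ge c\alpha^{-6}/r$, and \eqref{small} follows.
\end{proof}

\subsection{An estimate of the encounters at small angles}

Let $M(\alpha)$ be the number of indices $k$ for which $I_k\cap[0,S]$ contains an encounter of angle at most $\alpha$.

\begin{lemma}\label{tang}
Let $\alpha\ge\lambda$. Then $\E_\delta M(\alpha)\lesssim\alpha^2T$ in the one-particle setting. In the two-particle setting $\E_\delta[M(\alpha);\bar S=T]\lesssim\alpha^2T+\alpha$.
\end{lemma}

\begin{proof}
Since $M(\alpha)\le pT+1$, we may assume $\alpha\le r^{-4}$. Then $\alpha^2\le1/(2p)$. On each arc mark the points at times $0,\alpha^2,2\alpha^2,\dots$ after its beginning. With each marked point $(x,\vartheta)$, also mark $(x,\vartheta+\pi)$. This gives $O(T\alpha^{-2})$ marked points.

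Let $t\le S$ be an encounter of angle at most $\alpha$. Take an old point that realizes this angle, and the last marked time on its arc that does not come after it. By \eqref{hold} and $w\le5r\alpha^3$, one of the two points $z_0$ marked at that time satisfies
\begin{equation}\label{hit}
N_{z_0}(Z(s))\le r^4\alpha\qquad\text{for all } s\in[t-\alpha^2,t],\ s\ge0 .
\end{equation}
Choose one such $t$ for each index counted by $M(\alpha)$. No time belongs to more than two of the intervals in \eqref{hit}.

Suppose first that $z_0$ was marked on $Z$ at time $s_0$. Then $t\ge s_0+1/p$, so the interval in \eqref{hit} lies in $[\sigma,S]$, where $\sigma=(s_0+1/(2p))\wedge S$. If $\sigma<S$, then \eqref{chord} gives $N_{z_0}(Z(\sigma))\ge cp^{-1/2}$. By \eqref{small}, the expected time spent in $\{N_{z_0}\le r^4\alpha\}$ during $[\sigma,S]$ is $\tO(\alpha^6)$. Each interval has length $\alpha^2$, so these marked points contribute
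\[
\tO(\alpha^{-2}\cdot T\alpha^{-2}\cdot\alpha^6)=\tO(\alpha^2T)
\]
to the expectation of $M(\alpha)$.

For a point $z_0=(x_0,\vartheta)$ marked on the background, we use \eqref{small} with $\sigma=0$. Given $\cF_0$, its contribution is
\[
\tO\Big(\alpha^4\min\big(1,\alpha+N_{z_0}(Z(0))\big)^{-4}\Big).
\]
This bound also covers an encounter with $t<\alpha^2$, since then $N_{z_0}(Z(0))\le r^4\alpha$.

The angle $\theta_0$ is uniform and independent of the background. Averaging over it gives $\tO(\alpha^4h_0^{-3})$, where $h_0=\min(1,\alpha+|x_0|^{1/2})$. By \eqref{chord} and \eqref{few}, for $\alpha\le h<1$ there are $\tO(h^2/\alpha^2)$ marked points with $h_0\le h$. Summing over dyadic $h$ gives $\tO(\alpha)$. The points with $h_0\ge1/2$ give $\tO(\alpha^2T)$.
\end{proof}

\subsection{The proof of Theorem \ref{stop}}

On $\{S=S_3\}$ we have $M(\gamma)\ge1$, so Lemma~\ref{tang} gives the stated bounds for this event. In the two-particle setting, the event $\{\bar S<T\}$ is covered by the one-particle bound. We show that every other way of stopping has negligible probability. For $\{\int_0^T\nu\ge\delta\}$ this is Markov's inequality.

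\emph{The time $S_1$.} Take $f=\theta$ in \eqref{path}. On $\{S=S_1\}$ there is $s\le S-\lambda^2/r$ with $|\int_s^S\xi_f|\ge\frac12r^3\sqrt{S-s}$. Since $|\xi_f|\le Cr\delta^{-1/2}$, we can round the endpoints and find $s<t$ in $\ell\mathbb Z\cap[0,T]$ with
\[
\Big|\int_s^t\xi_f(\tau)\,d\tau\Big|\ge\tfrac14r^3\sqrt{t-s}.
\]
For a fixed pair of grid points,
\[
\int_s^t\xi_f(\tau)\,d\tau=\int_0^\ell\sum_{0\le j<(t-s)/\ell}\xi_f(s+u+j\ell)\,du .
\]
The terms of the sum are martingale differences. By Burkholder's inequality, the $L^m$ norm of the integral is at most $C_mr^{3/2}\sqrt{t-s}$ for every $m$. Markov's inequality and a union bound over the polynomially many pairs finish this case.

The other two cases use Khas'minskii's argument \cite{Kh}. Let $\Lambda$ be continuous, adapted and nondecreasing, with $\Lambda(0)=0$. Suppose that $\E_\delta[\Lambda(S)-\Lambda(\sigma)|\cF_\sigma]\le A$ for all stopping times $\sigma\le S$. Applying Markov's inequality at the times when $\Lambda$ reaches $0,2A,4A,\dots$, we get
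\begin{equation}\label{khas}
\PP_\delta(\Lambda(S)\ge2Aj)\le2^{-j},\qquad j=1,2,\dots
\end{equation}

\emph{The time $S_2$.} By \eqref{large}, the time spent in $\D(x,3)$ satisfies \eqref{khas} with $A=r$. Only $O(T^2)$ of these disks can be reached, so $\PP_\delta(S=S_2)\le CT^22^{-r/2}$.

\emph{The time $S_4$.} Fix $k$ and let
\[
\Lambda(t)=\frac1{\lambda^2}\int_{t_k\wedge t\wedge S}^{t\wedge S}\ \sum_{z_0\in\cN_k}\one_{\{N_{z_0}(Z(s))\le r^4\lambda\}}\,ds .
\]
As $\Lambda$ vanishes up to $t_k$, it suffices to check the hypothesis of \eqref{khas} for $\sigma\ge t_k\wedge S$. By \eqref{small} and Lemma~\ref{cells}(b), it holds with $A\lesssim1$, and hence with $A=K/r$.

If $S=S_4\in I_k$, apply Lemma~\ref{cells}(a) to all but the first of the $K$ separated encounters. This gives $\Lambda(S)\ge K-1$, an event of probability at most $C2^{-r/4}$. Summing over $k\le pT$ completes the proof. \qed

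\subsection{The weak convergence of measures}

We prove (i), the first sentence of (ii), and (iii). For (i), take $T=\lceil T_\delta\rceil$. By Theorem~\ref{stop} and \eqref{par}, in both settings
\[
\PP_\delta(S<T)\le C\delta^{-9\eta/10}(\delta^{2/3}T+\delta^{1/3})\longrightarrow0 .
\]

Let $g\in C_b^\infty(\R^2)$, let $\sigma\le\sigma'\le S$ be stopping times, and let $x_0$ be $\cF_\sigma$-measurable. Put $\psi(x)=g(T_\delta^{-1/2}(x-x_0))$. Then $\psi^\sharp$ is admissible with $W=C_gT^{-1/2}$ and $d=1$, and $|\psi^\sharp-\psi|\le C_gT^{-1/2}$. By \eqref{corr} and \eqref{dyn},
\begin{equation}\label{heat}
\Big|\E_\delta\Big[\psi(X(\sigma'))-\psi(X(\sigma))-\frac12\int_\sigma^{\sigma'}\Sigma:\nabla^2\psi(X)\,dt\,\Big|\,\cF_\sigma\Big]\Big|
\le C_g\big(T^{-1/2}+\lambda T^{1/2}\big).
\end{equation}
The right side tends to zero.

Choose $g(x)=1-\exp(-|x|^2)$, $x_0=X(\sigma)$ and $\sigma'=(\sigma+hT_\delta)\wedge S$. Then $\E_\delta\psi(X(\sigma'))\le Ch+o(1)$, uniformly in $\sigma$. Thus the increments of the process $T_\delta^{-1/2}X((T_\delta t)\wedge S)$, over vanishing intervals that follow stopping times, tend to zero in probability. The process is continuous and starts at zero, so its laws are tight by Aldous's criterion \cite{Al}.

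Now take $x_0=0$, an arbitrary $g$, and deterministic times stopped at $S$ in \eqref{heat}. Since $\PP_\delta(S<T)\to0$, every limit point solves the martingale problem for $\frac12\Sigma:\nabla^2$. This proves (i).

For the convergence in (ii), fix an integer $T\ge t_*$. Each $f\in C_b^\infty(\R^2\times\T)$ and all its translates are admissible with a constant weight and $d=1$, so the right side of \eqref{dyn} is $O(\lambda)$. The same argument gives tightness of $Z$ and shows that its limit points solve the martingale problem for $\cL$. That problem is well posed, since the associated stochastic equation has Lipschitz coefficients. Finally, $V-e(\theta)=O(r\sqrt\delta)$ uniformly.

For (iii) we compute a second moment with two particles in one medium. Several particles are used for the same purpose in three and more dimensions in \cite{BKR,T1}. We may assume $1\le\Psi\le2$. The mean of $\E[\Psi(\Xi^\delta)|H]$ tends to $\E\Psi(\Xi)$ by what we have proved. Its second moment is $\E[\Psi(\bar\Xi^\delta)\Psi(\Xi^\delta)]$ in the two-particle setting.

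Multiply $\PP_\delta$ by the density $\Psi(\bar\Xi^\delta)/\E_\delta\Psi(\bar\Xi^\delta)$. This density is $\cF_0$-measurable, independent of $\theta_0$ and at most $2$. Under the new measure, therefore, \eqref{dyn} and \eqref{heat} still hold, $\theta_0$ is still uniform, and the probability of $\{S<T\}$ still tends to zero. So $\Xi^\delta$ converges in law to $\Xi$ under the new measure as well. The second moment thus tends to $(\E\Psi(\Xi))^2$, and (iii) follows.

\subsection{The proof of \eqref{rate}}

The estimate is trivial if $\delta$ is bounded below or if $1+t>\lambda^{-2}$. Otherwise we work in the one-particle setting with $T=\lfloor t\rfloor+1$.

Let $P_s$ be the semigroup of $Z^0$. We first check that
\begin{equation}\label{semi}
\sup_{s\ge0}\,[P_sF]\le C[F].
\end{equation}
Derivatives in $x$ commute with $P_s$, so the pure $x$-derivatives obey this bound. The operator $\mathcal A=\partial_\theta a\partial_\theta$ is elliptic on $\T$, with smooth coefficients and a spectral gap. Its semigroup satisfies the standard bounds
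\[
\|\partial_\theta e^{s\mathcal A}g\|_{C^j}\le C\min\big(\|\partial_\theta g\|_{C^j},\ s^{-1/2}e^{-cs}\|g\|_{C^j}\big).
\]
Use them in Duhamel's formula
\[
P_sF=e^{s\mathcal A}F+\int_0^se^{(s-u)\mathcal A}\big(e(\theta)\cdot\nabla_xP_uF\big)\,du .
\]
For $j+1+|\beta|\le3$ they give
\[
\sup_s\|\partial_\theta^{j+1}\partial_x^\beta P_sF\|_\infty\le C[F]+C\sum_{i\le j}\sup_s\|\partial_\theta^i\nabla_x\partial_x^\beta P_sF\|_\infty .
\]
Induction on $j$ proves \eqref{semi}.

Next, sort the encounters by their angle into the classes $[\alpha,2\alpha)$ with $\alpha=2^j\gamma\le1$. Lemmas~\ref{cover} and \ref{tang} bound their total duration:
\begin{equation}\label{time}
\E_\delta\big|\cE\cap[0,S)\big|\lesssim\sum_\alpha\frac{K\delta}\alpha\,\E_\delta M(2\alpha)\lesssim K\delta T .
\end{equation}

Put $f_s=P_{t-s}F$ and $t'=t\wedge(S+\ell)$. The backward equation gives
\[
f_{t'}(Z(t'))-P_tF(Z(0))=\int_0^{t\wedge\ell}\cR_{f_s}(s)\,ds+\int_0^{(t-\ell)_+}\one_{\{s<S\}}\,\cR_{f_{s+\ell}}(s+\ell)\,ds .
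\]
By \eqref{semi}, each $f_s$ is admissible with $W=C[F]$ and $d=1$, and $|\cR_{f_s}|\lesssim\delta^{-1/2}[F]$. The first integral is therefore $\tO(\delta^{1/2}[F])$.

In the second integral, the times $s\in\cE$ contribute $\tO(K\delta^{1/2}T[F])$ to the expectation, by \eqref{time}. The other times contribute $\tO(\delta^{1/2}T[F])$, by \eqref{expand} and Lemma~\ref{local}. Finally, $t'=t$ unless $S<T$. By Theorem~\ref{stop},
\[
|\E_\delta F(Z(t))-\E F(Z^0(t))|\lesssim T\big(K\delta^{1/2}[F]+K^8\delta^{2/3}\|F\|_\infty\big).
\]
Returning to $\PP$ costs a negligible multiple of $\|F\|_\infty$. Since $r^kK^8\le K^9\le C\delta^{-\eta}$, this is \eqref{rate}. Theorem~\ref{main} is proved. \qed

\appendix

\section{The proofs of the geometric lemmas}\label{a:geom}

\noindent\textbf{The proof of Lemma \ref{cover}.}
By the definition of $S_4$, a greedy choice covers $\cE\cap I_k\cap[0,S')$ by at most $K$ intervals of length $\lambda^2$. Only the old arcs that meet $\D(X(t_k),1)$ can be encountered, and by \eqref{few} there are $\tO(1)$ of them. So it suffices to take two encounters $t,t'$ with the same arc, of angle at least $\alpha$, and to show that $\Delta=|t-t'|\le\lambda^2$ implies $\Delta\le5w/\alpha$.

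Let $(x,\vartheta)$ and $(x',\vartheta')$ be points of that arc within distance $w$ of $X(t)$ and $X(t')$. By \eqref{chord}, the time $h$ between them satisfies $h\le4w+4\Delta\le9\lambda^2$. We project on $n(\vartheta)$ and use \eqref{hold} on both pieces of path:
\begin{align*}
|(X(t')-X(t))\cdot n(\vartheta)|&\ge\tfrac12(\alpha-r^3\lambda)\Delta,\\
|(x'-x)\cdot n(\vartheta)|&\le2r^3h^{3/2}\le24r^3\lambda(w+\Delta).
\end{align*}
The two left sides differ by at most $2w$. Since $r^3\lambda/\alpha\le r^3K^{-4}\to0$, we conclude that $\Delta\le5w/\alpha$. \qed

\medskip
\noindent\textbf{The proof of Lemma \ref{cells}.}
For each $\vartheta\in\lambda\mathbb Z\cap[0,2\pi)$, fix a grid of rectangles with sides $\lambda^2$ along $e(\vartheta)$ and $\lambda^3$ along $n(\vartheta)$. Let $\cN_k$ consist of the pairs $(x_0,\vartheta)$ such that $x_0$ is the center of a rectangle of this grid that meets an old arc inside $\D(X(t_k),1)$.

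Given an encounter $t$, choose $\vartheta$ within $\lambda$ of $\theta(t)$, and a rectangle containing an old point within distance $w$ of $X(t)$. Let $z_0$ be the resulting point of $\cN_k$. By \eqref{hold}, on $[t-\lambda^2,t]$ the coordinates of $Z$ relative to $z_0$ are $O(\lambda^2)$, $O(r^3\lambda^3)$ and $O(r^3\lambda)$. This proves (a).

For (b), consider a curve whose coordinates along $e(\vartheta)$ and $n(\vartheta)$ have total variations $L_1$ and $L_2$. It meets $O(1+L_1\lambda^{-2}+L_2\lambda^{-3})$ rectangles of the grid. Together with \eqref{few}, this gives $\#\cN_k\lesssim\lambda^{-4}$. By dyadic summation, it remains to prove that
\begin{equation}\label{count}
\#\{z_0\in\cN_k:\ N_{z_0}(z)\le h\}\lesssim(h/\lambda)^4,\qquad\lambda\le h\le1 .
\end{equation}

Only $O(h/\lambda)$ directions $\vartheta$ can occur in \eqref{count}. Fix one of them. The rectangles to be counted lie in the box $Q$ centered at the position of $z$, with half-sides $2h^2$ along $e(\vartheta)$ and $2h^3$ along $n(\vartheta)$. Fix also one of the $\tO(1)$ relevant arcs, and let $J$ be the smallest time interval containing its visits to $Q$. By \eqref{chord}, $|J|\le Ch^2$, so $L_1\le Ch^2$ on $J$.

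If the velocity component along $n(\vartheta)$ vanishes somewhere in $J$, then \eqref{hold} gives $L_2\le Cr^3h^3$. Otherwise the corresponding coordinate is monotone on $J$, and $L_2\le4h^3$ because both endpoints lie in $Q$. In either case the arc meets $\tO(h^3/\lambda^3)$ of the rectangles, and \eqref{count} follows. \qed

\section{The proof of Lemma \ref{kol}}\label{a:kol}

Dividing $q_2$ and $q_3$ by $\sqrt{a_0}$ reduces the statement to $a_0=1$. The diffusion generated by $L_0$ is invariant under left translations for the group law
\[
q\circ q'=(q_1+q_1',\ q_2+q_2'+q_3q_1',\ q_3+q_3').
\]
Started at the origin, it has as Green function Kolmogorov's kernel
\[
\Gamma(q)=\one_{\{q_1>0\}}\frac{\sqrt3}{2\pi q_1^2}\exp\Big(-\frac{q_3^2}{q_1}+\frac{3q_2q_3}{q_1^2}-\frac{3q_2^2}{q_1^3}\Big)\le CN(q)^{-4}.
\]
Translations preserve Lebesgue measure, and the dilations $q\mapsto(s^2q_1,s^3q_2,sq_3)$ are automorphisms of the group. By homogeneity,
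\[
N(q\circ q')\le C(N(q)+N(q')),\qquad N(q^{-1})\le CN(q),\qquad|\{N\le s\}|=Cs^6 .
\]

Let $g=(1+N^{12})^{(\kappa-6)/12}$ and $\Phi(q)=\int\Gamma(q')g(q\circ q')\,dq'$. Put $\rho=1+N(q)$ and split the integral into three parts.
\begin{itemize}
\item Where $N(q')\le c\rho$, we have $g(q\circ q')\le C\rho^{\kappa-6}$, and $\Gamma$ has integral $O(\rho^2)$.
\item Where $c\rho<N(q')\le C\rho$, we have $\Gamma\le C\rho^{-4}$, and $g(q\circ q')$ has integral $O(\rho^\kappa)$.
\item Where $N(q')>C\rho$, the integrand is $O(N(q')^{\kappa-10})$.
\end{itemize}
Each part is $O(\rho^{\kappa-4})$, so $0\le\Phi\le C(1+N)^{\kappa-4}$.

The function $\Phi$ is the time integral of the semigroup applied to $g$, and that integrand tends to zero locally uniformly at large times. Hence $L_0\Phi=-g$ in distributions. The fields $\partial_3$ and $\partial_1+q_3\partial_2$, together with their commutator $\partial_2$, span $\R^3$. By H\"ormander's theorem \cite{Ho}, $\Phi$ is smooth. Moreover, for bounded open sets $U\Subset U'$ and each $k$ there is $m$ such that
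\[
\|u\|_{C^k(U)}\le C\big(\|u\|_{L^\infty(U')}+\|L_0u\|_{C^m(U')}\big).
\]

Apply this on $U'=\{1/2<N<2\}$ to $u(q)=s^{4-\kappa}\Phi(s^2q_1,s^3q_2,sq_3)$, with $s\ge1$. On $U'$ the function $u$ and all derivatives of $L_0u=-(s^{-12}+N^{12})^{(\kappa-6)/12}$ are bounded uniformly in $s$. This gives the derivative bounds on $\{N=s\}$. On $\{N\le1\}$ they hold by smoothness. \qed

\begin{thebibliography}{99}

\bibitem{Al} D. Aldous, Stopping times and tightness, Ann. Probab. 6 (1978), 335--340.

\bibitem{BKR} G. Bal, T. Komorowski and L. Ryzhik, Self-averaging of Wigner transforms in random media, Comm. Math. Phys. 242 (2003), 81--135.

\bibitem{BNPP} G. Basile, A. Nota, F. Pezzotti and M. Pulvirenti, Derivation of the Fick's law for the Lorentz model in a low density regime, Comm. Math. Phys. 336 (2015), 1607--1636.

\bibitem{BNP} G. Basile, A. Nota and M. Pulvirenti, A diffusion limit for a test particle in a random distribution of scatterers, J. Stat. Phys. 155 (2014), 1087--1111.

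\bibitem{BL} T. Bodineau and P. Le Bris, Linear Landau equation as a limit of a tagged particle in mean field interaction with a free gas, arXiv:2602.16440.

\bibitem{CG} R. Catellier and M. Gubinelli, Averaging along irregular curves and regularisation of ODEs, Stochastic Process. Appl. 126 (2016), 2323--2366.

\bibitem{Da} Yu. A. Davydov, Convergence of distributions generated by stationary stochastic processes, Theory Probab. Appl. 13 (1968), 691--696.

\bibitem{DGL} D. D\"urr, S. Goldstein and J. L. Lebowitz, Asymptotic motion of a classical particle in a random potential in two dimensions: Landau model, Comm. Math. Phys. 113 (1987), 209--230.

\bibitem{Ho} L. H\"ormander, Hypoelliptic second order differential equations, Acta Math. 119 (1967), 147--171.

\bibitem{KP} H. Kesten and G. C. Papanicolaou, A limit theorem for stochastic acceleration, Comm. Math. Phys. 78 (1980), 19--63.

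\bibitem{Kh} R. Z. Khas'minskii, On positive solutions of the equation $\mathfrak Au+Vu=0$, Theory Probab. Appl. 4 (1959), 309--318.

\bibitem{KR3} T. Komorowski and L. Ryzhik, Diffusion in a weakly random Hamiltonian flow, Comm. Math. Phys. 263 (2006); arXiv:math-ph/0505082.

\bibitem{KR2} T. Komorowski and L. Ryzhik, The stochastic acceleration problem in two dimensions, Israel J. Math. 155 (2006); arXiv:math-ph/0505083.

\bibitem{LT} C. Lutsko and B. T\'oth, Invariance principle for the random Lorentz gas -- beyond the Boltzmann-Grad limit, Comm. Math. Phys. 379 (2020), 589--632.

\bibitem{T1} B. T\'oth, Semi-quenched invariance principle for the random Lorentz gas -- beyond the Boltzmann-Grad limit, arXiv:2501.00519.

\bibitem{T2} B. T\'oth, Large-scale behaviour of random motions with long memory, Lecture 4, summer school ``PDE and Probability'', Sorbonne Universit\'e, Paris, June 2025.

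\end{thebibliography}

\end{document}
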